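\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
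\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\FPdim}{\mathsf{FPdim}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Vect}{\mathsf{Vec}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[Fusion categories of twice-odd dimension]{A normal complement theorem for fusion categories\\ of twice-odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18M20, 16T05}
\keywords{Fusion category, modular category, normal complement, semisimple Hopf algebra}

\begin{document}

\begin{abstract}
We prove that every complex fusion category of Frobenius--Perron dimension $2m$, with $m$ odd, is a $\ZZ/2$-extension or a $\ZZ/2$-equivariantization of a fusion category of dimension $m$. This generalizes the classical theorem that a group of twice-odd order has a subgroup of index two, and no condition is placed on $m$. In particular, a semisimple Hopf algebra of twice-odd dimension, or its dual, has a central group-like element of order two. These results come from a structure theorem for integral modular categories whose dimension is even and not divisible by $8$.
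\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This article carries over to fusion categories the first case of Burnside's normal complement theorem: a group of order $2m$, with $m$ odd, has a normal subgroup of order $m$. The ground field is $\CC$ throughout. For groups, one takes the kernel of the sign of the regular permutation representation, and an involution shows that this sign is non-trivial. A fusion category has no such permutation representation, and it need not have an invertible object of order two when its dimension is even. So one is led to ask whether a fusion category, or a semisimple Hopf algebra, of dimension $2m$ must be built from one of dimension $m$.

\smallskip

The known results in this direction restrict the prime factorization of $m$. Fusion categories of dimension $pq$ are classified in \cite{EGO}. Those of dimension $p^aq^b$ are solvable, and the integral ones of dimension $pqr$ are group-theoretical, by work of Etingof--Nikshych--Ostrik \cite{ENO2}. In the braided setting there are structure theorems for modular categories of dimension $4m$ with $m$ odd and square-free \cite{BGNPRW}, and for almost square-free dimensions \cite{DN,BD}. To our knowledge, the question has been open for general $m$, even for Hopf algebras. We answer it here. The terminology is reviewed in Section~\ref{sec:prelim}.

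\begin{theorem}[Theorem~\ref{thm:fusion}]\label{thm:fusion-intro}
Let $\cC$ be a fusion category with $\FPdim(\cC)=2m$, where $m$ is an odd integer. Then $\cC$ is a $\ZZ/2$-extension or a $\ZZ/2$-equivariantization of a fusion category of Frobenius--Perron dimension $m$.
\end{theorem}

The proof takes place in the Drinfeld center, and uses the action of $\SL_2(\ZZ)$ on its fusion algebra. By the congruence subgroup theorem of Ng--Schauenburg \cite{NS2}, this action is a product of commuting actions, one for each prime. In Section~\ref{sec:integrality}, we show that the factor at a prime $p$ has no denominators away from $p$ [Corollary~\ref{cor:integral}]. The argument refines the proofs of Cauchy's theorem by Kashina--Sommerh\"auser--Zhu \cite{KSZ} and Ng--Schauenburg \cite{NS1}; see Remark~\ref{rem:cauchy}.

\smallskip

In Section~\ref{sec:modular}, we combine this with a count of the kind used by Brauer--Feit \cite{BF} for blocks of finite groups. If $4$ divides the dimension exactly, then the factor at $2$ preserves the span of four simple objects, one of them the unit, and acts there through a complex Hadamard matrix [Proposition~\ref{prop:hadamard}]. The dimensions of these objects satisfy a linear relation and some divisibility conditions, which yield the following result.

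\begin{theorem}[Theorem~\ref{thm:modular}]\label{thm:modular-intro}
Let $\cM$ be an integral modular category whose dimension is even and not divisible by $8$. Then at least one of the following statements holds.
\begin{enumerate}[(a),font=\upshape]
\item $\cM$ is the Deligne product of a pointed modular category of dimension $2$ or $4$ and a modular category of odd dimension.
\item $\cM$ has a Tannakian subcategory $\Rep(\ZZ/2)$, and the associated category of local modules has odd dimension.
\item $\cM$ has a fusion subcategory with the fusion rules of $\Rep(A_4)$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:fusion}, we use the canonical Lagrangian algebra to show that a Drinfeld center falls under (b). This gives Theorem~\ref{thm:fusion-intro}, along with the two consequences below.

\begin{corollary}[Corollary~\ref{cor:hopf}]
If $H$ is a semisimple Hopf algebra of twice-odd dimension, then $H$ or $H^*$ has a central group-like element of order two.
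\end{corollary}

\begin{corollary}[Corollary~\ref{cor:solvable}]
A fusion category of dimension $2m$, with $m>1$ odd, has a non-trivial proper fusion subcategory. If $m$ has at most two prime divisors, then the category is solvable.
\end{corollary}

Section~\ref{sec:examples} contains examples showing that the hypotheses are needed, and an application to the simple fusion rings of Liu--Palcoux--Ren \cite{LPR}. All of our results assume semisimplicity. We do not settle the corresponding problem for non-semisimple Hopf algebras; see Question~\ref{ques:nonss}.

\section{Preliminaries on fusion and modular categories}\label{sec:prelim}

Here we fix notation and state the results that are used without proof. These concern fusion categories [Section~\ref{sec:prelim-fusion}], modular data [Section~\ref{sec:prelim-data}], the congruence property [Section~\ref{sec:prelim-cong}], and local modules [Section~\ref{sec:prelim-local}]. General references are \cite{BK} and \cite{EGNO}.

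\subsection{Fusion categories}\label{sec:prelim-fusion}
By the {\it dimension} of a fusion category $\cC$, or of an object $X$, we mean its Frobenius--Perron dimension, and we write $d_X:=\FPdim(X)$. The category is {\it integral} if every $d_X$ is an integer. It then has a unique spherical structure whose quantum dimensions are the $d_X$ \cite[Propositions~8.23 and~8.24]{ENO1}, and we always use this structure. If $\cC$ is integral, then its Drinfeld center $\cZ(\cC)$ is an integral modular category of dimension $\FPdim(\cC)^2$.

For a finite group $G$, a {\it $G$-extension} of $\cD$ is a faithfully $G$-graded fusion category with neutral component $\cD$. A {\it $G$-equivariantization} of $\cD$ is the category of equivariant objects for an action of $G$ on $\cD$. Both have dimension $|G|\,\FPdim(\cD)$.

\begin{proposition}\label{prop:known}
Let $\cC$ be a fusion category.
\begin{enumerate}[(1),font=\upshape]
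\item \textup{\cite[Theorem~3.10]{GN}} If $\FPdim(\cC)\in\ZZ$ and $\cC$ is not integral, then $\cC$ is faithfully graded by a non-trivial elementary abelian $2$-group.
\item \textup{\cite[Propositions~2.9 and~2.10]{ENO2}} Let $\Rep(G)\subset\cZ(\cC)$ be a Tannakian subcategory. If the forgetful functor sends it into $\Vect\subset\cC$, then $\cC$ is a $G$-extension. If the forgetful functor is fully faithful on it, then $\cC$ is a $G$-equivariantization. \qed
\end{enumerate}
\end{proposition}

\subsection{Modular data and the fusion algebra}\label{sec:prelim-data}

\begin{notation}\label{not:M}
Until the end of Section~\ref{sec:modular}, $\cM$ is an integral (semisimple) modular category with braiding $c$, twist $\theta$, and quantum trace $\tr$. We write $\Irr(\cM)$ for its set of simple objects, and put $D:=\FPdim(\cM)^{1/2}>0$. Let $A:=\Gr(\cM)\otimes\CC$ be the fusion algebra, with $\Irr(\cM)$ as an orthonormal basis. Operators on $A$ are identified with matrices in this basis, and $N_a$ denotes multiplication by $a\in A$.
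\end{notation}

The matrix
\[
S_{XY}:=D^{-1}\tr(c_{Y,X^*}\,c_{X^*,Y})
\]
is symmetric and unitary, and $S_{X\one}=d_X/D$. The characters of $A$ are the maps $\chi_X$, for $X\in\Irr(\cM)$, given by $\chi_X(Y)=S_{XY}/S_{X\one}$. These values are algebraic integers. We have $\chi_\one(Y)=d_Y$, and
\begin{equation}\label{eq:symmetry}
D\,S_{XY}=d_X\,\chi_X(Y)=d_Y\,\chi_Y(X).
\end{equation}
The Verlinde formula reads
\begin{equation}\label{eq:verlinde}
N_a=S^{-1}\diag(\chi_X(a))\,S .
\end{equation}
Let $e_X\in A$ be the primitive idempotent with $\chi_X(e_X)=1$. By \eqref{eq:verlinde}, the coefficient of $\one$ in $e_X$ is $d_X^2/D^2$.

If $g$ is invertible, then its double braiding with a simple object is a scalar. Hence
\begin{equation}\label{eq:invertible}
\chi_{g\otimes Y}(W)=\xi_g(W)\,\chi_Y(W)\qquad\text{for } Y,W\in\Irr(\cM),
\end{equation}
where $\xi_g(W)$ is a root of unity independent of $Y$. The map $g\mapsto\theta_g$ is a quadratic form on the group of invertible objects, and $c_{g,g}=\theta_g\,\mathrm{id}$. So an invertible object of order two with $\theta_g=1$ generates a Tannakian subcategory $\Rep(\ZZ/2)$.

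\subsection{The congruence property}\label{sec:prelim-cong}
Consider the following elements of $\SL_2(\ZZ)$:
\[
\fs=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\ft=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\fu=\fs^{-1}\ft\fs=\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
\]
They satisfy
\begin{equation}\label{eq:relations}
(\fs\ft)^3=\fs^2,\qquad \ft\fu\ft=\fs^{-1},
\end{equation}
and $\ft,\fu$ generate the group. The twists $\theta_X$ are roots of unity. For a suitable root of unity $\gamma$, there is a unitary representation $\rho$ of $\SL_2(\ZZ)$ on $A$ with
\[
\rho(\fs)=S,\qquad \rho(\ft)=T:=\gamma^{-1}\diag(\theta_X);
\]
see \cite[Section~3.1]{BK}. Put $U:=\rho(\fu)=S^{-1}TS$. By \eqref{eq:verlinde}, $U$ commutes with every $N_a$.

\begin{theorem}[{\cite{NS2}, \cite[Theorem~II]{DLN}}]\label{thm:congruence}
Let $n$ be the order of $T$. Then $\rho$ factors through $\SL_2(\ZZ/n)$, and its matrices have entries in $\QQ(\zeta_n)$. For each $a\in(\ZZ/n)^\times$, the matrix $\rho(\diag(a,a^{-1}))$ is a signed permutation matrix, equal to $\sigma(S)S^{-1}$ for some $\sigma\in\operatorname{Gal}(\QQ(\zeta_n)/\QQ)$. \qed
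\end{theorem}

As $\cM$ is integral, each such $\sigma$ fixes the row $(d_Y/D)_Y$ of $S$ up to a sign. Therefore
\begin{equation}\label{eq:fixunit}
\rho(\diag(a,a^{-1}))\,\one=\pm\one .
\end{equation}

\begin{notation}[$\rho_p,\ \rho_{p'}$]\label{not:local}
For a prime $p$, write $n=n_pn_{p'}$, where $n_p$ is a power of $p$ and $p\nmid n_{p'}$. The decomposition $\SL_2(\ZZ/n)=\SL_2(\ZZ/n_p)\times\SL_2(\ZZ/n_{p'})$ gives unitary representations $\rho_p$ and $\rho_{p'}$ of $\SL_2(\ZZ)$, with commuting images, such that $\rho(\fg)=\rho_p(\fg)\rho_{p'}(\fg)$. We write $S_p,T_p,U_p$ for the images of $\fs,\ft,\fu$ under $\rho_p$, and similarly for $p'$. Note that $T_p$ and $T_{p'}$ are the $p$-part and the prime-to-$p$ part of the finite order matrix $T$, and likewise for $U$.
\end{notation}

\subsection{Local modules}\label{sec:prelim-local}
Let $L$ be a connected \'etale algebra in $\cM$ with trivial twist. Its local modules form a modular category of dimension $D^2/d_L^2$ \cite[Theorem~4.5]{KO}. The forgetful map from the fusion algebra of this category to $A$ intertwines the normalized $S$-matrices \cite[Theorem~4.1]{KO}.

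When $\cM=\cZ(\cC)$, this applies to the canonical Lagrangian algebra, which is the image of $\one$ under the right adjoint of the forgetful functor. Its category of local modules is $\Vect$; see \cite[Section~4]{DMNO}. We record the outcome.

\begin{proposition}\label{prop:lagrangian}
Suppose that $\cM=\cZ(\cC)$ for an integral fusion category $\cC$. Then there is an element $L=\sum_X\ell_X X\in A$, with $\ell_X\in\ZZ_{\ge0}$ and $\ell_\one=1$, such that $SL=L$, and $\ell_X=0$ whenever $\theta_X\neq1$. \qed
\end{proposition}

\section{Integrality of the modular representation}\label{sec:integrality}

In this section, we locate the denominators of the matrices $\rho_p(\fg)$. We express a cabling operation in terms of $\rho$ in Section~\ref{sec:cabling}, and compare it with the Frobenius map in Section~\ref{sec:denominators}.

\begin{notation}
A {\it place over $p$} is a valuation $v$ on $\overline{\QQ}\subset\CC$ extending the $p$-adic valuation. We write $\cO_v$ for its valuation ring, and $\equiv$ for congruence modulo the maximal ideal. The residue field is $\overline{\mathbb{F}}_p$. A vector or a matrix is {\it $v$-integral} if its entries lie in $\cO_v$.
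\end{notation}

\subsection{Cabling}\label{sec:cabling}
Fix $r\ge1$ and $X\in\Irr(\cM)$. Let $\sigma_1,\dots,\sigma_{r-1}$ be the braid generators acting on $X^{\otimes r}$, and put
\[
w_j:=\sigma_{j-1}\cdots\sigma_1,\qquad \beta_X:=\theta_X\,w_r .
\]
Since $w_r^r$ is the full twist, we have $\beta_X^r=\theta_{X^{\otimes r}}$. Define a linear map $\psi_r\colon A\to A$ on simple objects by
\[
\psi_r(X):=\sum_{Y\in\Irr(\cM)}\Tr\big(\beta_X\mid\Hom(Y,X^{\otimes r})\big)\,Y .
\]
The next lemma is a case of the formula for generalized Frobenius--Schur indicators in \cite[Section~5]{NS2}. We include a proof in our conventions.

\begin{lemma}\label{lem:cabling}
For all $a\in A$, we have $\psi_r(a)=\rho(\ft^r\fs)^{-1}\,N_a\,\rho(\ft^r\fs)\,\one$.
\end{lemma}

\begin{proof}
We may take $a=X$ simple. Let $Z$ be simple, and let $J_j$ be the double braiding of $Z^*$ with $X^{\otimes j}$. The braid relations give $J_j=J_{j-1}\,w_jJ_1w_j^{-1}$, where identity morphisms are omitted. Hence, for $j\ge2$ and $i\ge0$,
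\[
J_j\,w_j\,J_1^{\,i}=J_{j-1}\,\sigma_{j-1}\,w_{j-1}\,J_1^{\,i+1}
\]
on $Z^*\otimes X^{\otimes j}$. On the right side, only $\sigma_{j-1}$ involves the last strand, and its partial trace is $\theta_X$. So $\tr(J_jw_jJ_1^{\,i})=\theta_X\tr(J_{j-1}w_{j-1}J_1^{\,i+1})$. By induction,
\[
\tr(J_r\,\beta_X)=\theta_X^r\tr(J_1^{\,r})=\theta_Z^{-r}\sum_W[Z^*\otimes X:W]\,\theta_W^r\,d_W .
\]
By naturality of the braiding, the left side is the coefficient of $Z$ in $D\,S\psi_r(X)$. We have $[Z^*\otimes X:W]=[X\otimes W^*:Z]$, and duality preserves twists and dimensions. So the right side is the coefficient of $Z$ in $D\,T^{-r}N_XT^rS\,\one$. This proves the formula.
\end{proof}

\begin{lemma}\label{lem:frobenius}
Let $v$ be a place over $p$. If $x\in A$ is $v$-integral and $x^2\equiv0$, then $\psi_p(x)\equiv0$.
\end{lemma}

\begin{proof}
For each simple $Y$, choose $\lambda_Y$ with $\lambda_Y^p=\theta_Y$, and put $\Lambda:=\diag(\lambda_Y)$. The eigenvalues of $\beta_X$ on $\Hom(Y,X^{\otimes p})$ are $p$-th roots of $\theta_Y$, so they are all congruent to $\lambda_Y$. Thus $\psi_p(X)\equiv\Lambda(X^p)$ for every simple $X$.

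Write $x=\sum x_XX$, and choose a $v$-integral $y=\sum y_XX$ with $y_X^p\equiv x_X$. Since $\Gr(\cM)$ is commutative,
\[
\psi_p(x)\equiv\Lambda\Big(\sum_X y_X^pX^p\Big)\equiv\Lambda(y^p).
\]
Raising coefficients to the $p$-th power is a ring automorphism of $\Gr(\cM)\otimes\overline{\mathbb{F}}_p$, and it sends the class of $y$ to the class of $x$. Hence $y^2\equiv0$, and so $y^p\equiv0$.
\end{proof}

\subsection{Denominators of the local factors}\label{sec:denominators}

\begin{proposition}\label{prop:idempotent}
Let $v$ be a place over $p$, and let $e\in A$ be an idempotent such that $N_e$ commutes with $T_p$. Then $e$ is $v$-integral.
\end{proposition}

\begin{proof}
Suppose not. The coefficients of $e$ are algebraic, so there is a scalar $\lambda\equiv0$ such that $x:=\lambda e$ is $v$-integral and $x\not\equiv0$. Then $x^2=\lambda x\equiv0$. By Lemma~\ref{lem:frobenius}, $\psi_p(x)\equiv0$.

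We now compute $\psi_p(x)$ in another way. The matrix $N_x$ commutes with $T_p$ and with $U_p$, hence with the image of $\rho_p$. So Lemma~\ref{lem:cabling} becomes
\[
\psi_p(x)=\rho_{p'}(\ft^p\fs)^{-1}\,N_x\,\rho_{p'}(\ft^p\fs)\,\one .
\]
Let $q$ be an inverse of $p$ modulo $n_{p'}$. In $\SL_2(\ZZ/n_{p'})$, we have
\[
\ft^p\fs=\begin{pmatrix}p&-1\\1&0\end{pmatrix}=\fu^{-q}\begin{pmatrix}p&0\\0&q\end{pmatrix}\ft^{-q}.
\]
Therefore $\rho_{p'}(\ft^p\fs)=U_{p'}^{-q}\,G\,T_{p'}^{-q}$, where $G$ is a signed permutation matrix with $G\one=\pm\one$, by Theorem~\ref{thm:congruence} and \eqref{eq:fixunit}. As $U_{p'}$ commutes with $N_x$, we obtain
\[
\psi_p(x)=T_{p'}^{\,q}\,G^{-1}N_x\,G\,T_{p'}^{-q}\,\one=\eta\,T_{p'}^{\,q}\,G^{-1}x
\]
for a root of unity $\eta$. So the coefficients of $\psi_p(x)$ are those of $x$, permuted and multiplied by roots of unity. This contradicts $x\not\equiv0$.
\end{proof}

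\begin{corollary}\label{cor:integral}
For each prime $p$, the matrices $\rho_{p'}(\fg)$ are integral at the places over $p$, and the matrices $\rho_p(\fg)$ are integral at the places over all other primes.
\end{corollary}

\begin{proof}
By \eqref{eq:verlinde}, the spectral projections of $U_{p'}=S^{-1}T_{p'}S$ have the form $N_e$ for idempotents $e\in A$. They are polynomials in $U_{p'}$, so they commute with $T_p$. By Proposition~\ref{prop:idempotent}, they are integral at the places over $p$. Hence so is $U_{p'}$, whose eigenvalues are roots of unity. The finite order matrices $T_{p'}$ and $U_{p'}$ generate the image of $\rho_{p'}$, which gives the first claim.

For a prime $l\ne p$, the matrices $T_p$ and $U_p$ are powers of $T_{l'}$ and $U_{l'}$. So the second claim follows from the first, applied to $l$.
\end{proof}

\begin{remark}\label{rem:cauchy}
If $T_p$ is scalar, then Proposition~\ref{prop:idempotent} applies to $e_\one$ and shows that $p\nmid D^2$. This is Cauchy's theorem for $\cM$. The congruence between the trace of a rotation of order $p$ and the dimension of the underlying space is taken from the proofs of that theorem in \cite{KSZ,NS1}. What we add is that the argument applies to any idempotent commuting with $T_p$, so it remains useful when $p$ divides the dimension.
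\end{remark}

\section{Modular categories of dimension not divisible by \texorpdfstring{$8$}{8}}\label{sec:modular}

We state the structure theorem in Section~\ref{sec:main}. Its proof occupies Section~\ref{sec:blocks}, on the shape of $S_2$, and Section~\ref{sec:principal}, on the dimensions of the objects linked to the unit.

\begin{notation}\label{not:k}
In this section, $D^2$ is $2^k$ times an odd integer, with $k\in\{1,2\}$. We fix a place $v$ over $2$. A simple object $X$ is {\it odd} or {\it even} according to the parity of $d_X$. We write $\epsilon_X$ for the $2$-part of the root of unity $\theta_X$. So $\epsilon_\one=1$, and $T_2$ is $\diag(\epsilon_X)$ times a root of unity.
\end{notation}

\subsection{Main result: a trichotomy}\label{sec:main}

\begin{theorem}\label{thm:modular}
At least one of the following statements holds.
\begin{enumerate}[(a),font=\upshape]
\item $\cM\simeq\cP\boxtimes\cM_0$, where $\cP$ is a pointed modular category of dimension $2^k$ and $\cM_0$ is a modular category of odd dimension.
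\item $k=2$, and $\cM$ has a Tannakian subcategory $\Rep(\ZZ/2)$. The local modules over its regular algebra form a modular category of odd dimension.
\item $k=2$, and $\cM$ has a fusion subcategory with the fusion rules of $\Rep(A_4)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The three cases come from those of Proposition~\ref{prop:cases} below. In the first case, we use that a modular subcategory splits off as a Deligne factor \cite[Theorem~4.2]{Mue}. In the second case, the local modules have dimension $D^2/4$ by Section~\ref{sec:prelim-local}.
\end{proof}

\subsection{Blocks and Hadamard matrices}\label{sec:blocks}

\begin{definition}
Two simple objects $X,Y$ lie in the same {\it block} if $\chi_X(W)\equiv\chi_Y(W)$ for all simple $W$. An {\it odd class} is a non-empty set consisting of all the odd objects of a block. The {\it principal class} $B$ is the odd class containing $\one$.
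\end{definition}

\begin{lemma}\label{lem:size}
Every odd class has at least $2^k$ elements.
\end{lemma}

\begin{proof}
Let $b$ be a block. We first check that $e_b:=\sum_{X\in b}e_X$ is $v$-integral. For $X\in b$ and $Y\notin b$, pick a simple $W$ such that $\chi_X(W)-\chi_Y(W)$ is a unit of $\cO_v$. Then
\[
\frac{W-\chi_Y(W)\one}{\chi_X(W)-\chi_Y(W)}
\]
is $v$-integral, and it is sent to $1$ by $\chi_X$ and to $0$ by $\chi_Y$. Let $f_X$ be the product of these elements over all $Y\notin b$. Evaluating characters shows that $e_b=\one-\prod_{X\in b}(\one-f_X)$, which is $v$-integral.

The coefficient of $\one$ in $e_b$ is $\sum_{X\in b}d_X^2/D^2$. So $2^k$ divides $\sum_{X\in b}d_X^2$. Modulo $4$, this sum is the number of odd objects in $b$. That number is therefore divisible by $2^k$.
\end{proof}

\begin{proposition}\label{prop:hadamard}
Every odd class $b$ has exactly $2^k$ elements, and its span is invariant under $\rho_2$. For all $X,Y\in b$, the number $2^{k/2}(S_2)_{XY}$ is a root of unity.
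\end{proposition}

\begin{proof}
Put $K:=2^{k/2}S_2$, so that
\begin{equation}\label{eq:K}
K=(2^{k/2}S)\,S_{2'}^{-1}=S_{2'}^{-1}\,(2^{k/2}S).
\end{equation}
At every place over $2$, the number $2^{k/2}/D$ is a unit, so $2^{k/2}S$ is integral by \eqref{eq:symmetry}. By Corollary~\ref{cor:integral}, $S_{2'}^{\pm1}$ is integral at these places, and $S_2$ is integral at all the others. Thus the entries of $K$ are algebraic integers. They lie in a cyclotomic field.

Next, we reduce at $v$. By \eqref{eq:symmetry}, row $X$ of $2^{k/2}S$ is $(2^{k/2}/D)\,d_X\chi_X$. Its reduction is zero if $X$ is even. If $X$ is odd, then its reduction is non-zero, because $\chi_X(\one)=1$, and it depends only on the odd class of $X$. By the first equality in \eqref{eq:K}, the rows of $K$ have the same properties. By the second equality and the symmetry of $S$, so do the columns of $K$.

Let $Y$ lie in an odd class $b$. By the previous paragraph, the set of $X$ with $K_{XY}\not\equiv0$ is a non-empty union of odd classes, and it depends only on $b$. Call this set $\pi(b)$. It has at least $2^k$ elements by Lemma~\ref{lem:size}. On the other hand, $S_2$ is unitary, so
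\[
\sum_X|K_{XY}|^2=2^k .
\]
Each non-zero term is a totally positive algebraic integer. By the inequality of arithmetic and geometric means, the average of its Galois conjugates is at least $1$, with equality only if the term equals $1$. Averaging the displayed equation, we find that column $Y$ has exactly $2^k$ non-zero entries, each of absolute value $1$. They are roots of unity by Kronecker's theorem. It follows also that $\pi(b)$ is a single odd class with $2^k$ elements, and that $S_2$ maps the span of $b$ into the span of $\pi(b)$.

As $S_2$ is injective and $|b|\ge2^k$, we get $|b|=2^k$, and $S_2$ maps the span of $b$ onto the span of $\pi(b)$. So $\pi$ is a permutation of the odd classes. Finally, $T_2$ is diagonal and $(S_2T_2)^3=S_2^2$ by \eqref{eq:relations}. Hence $\pi^3=\pi^2$, and $\pi$ is the identity.
\end{proof}

\subsection{The principal class}\label{sec:principal}

\begin{lemma}\label{lem:gauss}
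We have $\big|\sum_{X\in B}\epsilon_X\big|=2^{k/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:relations}, $S_2^{-1}T_2S_2=U_2=T_2^{-1}S_2^{-1}T_2^{-1}$. Take the absolute value of the $(\one,\one)$ entry and use Proposition~\ref{prop:hadamard}. The left side gives $2^{-k}|\sum_{X\in B}\epsilon_X|$, and the right side gives $2^{-k/2}$.
\end{proof}

\begin{lemma}\label{lem:group}
If $g\in B$ is invertible, then $g\otimes B=B$. In particular, the invertible objects in $B$ form a group.
\end{lemma}

\begin{proof}
Let $Y\in B$, and let $W$ be simple. By \eqref{eq:invertible},
\[
\chi_{g\otimes Y}(W)=\xi_g(W)\chi_Y(W)\equiv\xi_g(W)\chi_\one(W)=\chi_g(W)\equiv\chi_\one(W).
\]
Since $g\otimes Y$ is odd, it lies in $B$.
\end{proof}

For a root of unity $\omega$, let $P_\omega$ be the diagonal projection onto the span of the simple objects with $\epsilon_X=\omega$, and put $e_{[\omega]}:=\sum_{\epsilon_X=\omega}e_X$. The matrix $P_\omega$ is a polynomial in $T_2$, so it commutes with $S_{2'}$. Thus \eqref{eq:verlinde} gives
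\begin{equation}\label{eq:projector}
N_{e_{[\omega]}}=S^{-1}P_\omega S=S_2^{-1}P_\omega S_2 .
\end{equation}
We call $Z\in B$ {\it isolated} if $\epsilon_X\ne\epsilon_Z$ for every other $X\in B$.

\begin{lemma}\label{lem:isolated}
Let $Z\in B$ be isolated, and put $\omega:=\epsilon_Z$. There are roots of unity $\zeta_X$, for $X\in B$, with $\zeta_\one=1$, such that
\begin{equation}\label{eq:isolated}
e_{[\omega]}=2^{-k}\sum_{Y\in B}\overline{\zeta_Y}\,Y
\qquad\text{and}\qquad
e_{[\omega]}X=\zeta_X\,e_{[\omega]}\quad\text{for } X\in B .
\end{equation}
Moreover, the following statements hold.
\begin{enumerate}[(1),font=\upshape]
\item $d_X$ divides $d_Z$ for all $X\in B$.
\item If $Z\ne\one$, then $\sum_{Y\in B}\overline{\zeta_Y}\,d_Y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:projector} and Proposition~\ref{prop:hadamard}, for $X\in B$ we have
\[
e_{[\omega]}X=(S_2)_{ZX}\sum_{Y\in B}\overline{(S_2)_{ZY}}\;Y .
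\]
This yields \eqref{eq:isolated} with $\zeta_X:=(S_2)_{ZX}/(S_2)_{Z\one}$.

Applying $\chi_Z$ to the second equation in \eqref{eq:isolated} gives $\chi_Z(X)=\zeta_X$. By \eqref{eq:symmetry}, the rational number $d_Z/d_X$ equals the algebraic integer $\zeta_X^{-1}\chi_X(Z)$. This proves (1). If $Z\neq\one$, then $\omega\ne1$, and so $\chi_\one(e_{[\omega]})=0$. Now the first equation in \eqref{eq:isolated} gives (2).
\end{proof}

\begin{proposition}\label{prop:cases}
One of the following statements holds.
\begin{enumerate}[(a),font=\upshape]
\item $\one$ is isolated, and $B$ is the set of simple objects of a pointed modular subcategory.
\item $k=2$, and $B$ contains an invertible object $g$ of order two with $\theta_g=1$.
\item $k=2$, and $B=\{\one,g,g^2,Z\}$, where $g$ is invertible of order three and
\[
gZ=Z,\qquad Z^2=\one+g+g^2+2Z .
\]
Moreover, $\omega:=\epsilon_Z\ne1$, and $4e_{[\omega]}=\one+g+g^2-Z$.
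\end{enumerate}
\end{proposition}

\begin{proof}
First, suppose that $\one$ is isolated. By Lemmas~\ref{lem:isolated}(1) and~\ref{lem:group}, $B$ is a group of invertible objects of order $2^k$. A quadratic form on a $2$-group takes values of $2$-power order, so $\theta_g=\epsilon_g$ on $B$. Let $B_0$ be the radical of the associated bicharacter on $B$. Then $\theta$ restricts to a character of $B_0$, and
\[
\Big|\sum_{g\in B}\theta_g\Big|^2=|B|\sum_{g\in B_0}\theta_g\in\{0,\ |B|\,|B_0|\}.
\]
By Lemma~\ref{lem:gauss}, $B_0$ is trivial. So (a) holds.

Now suppose that $\one$ is not isolated. Lemma~\ref{lem:gauss} rules this out for $k=1$, so $k=2$. Write $B=\{\one,X,Y,Z\}$ with $\epsilon_X=1$. If $\epsilon_Y=\epsilon_Z$, then Lemma~\ref{lem:gauss} gives $|1+\epsilon_Z|=1$. This would make $\epsilon_Z$ a primitive cube root of unity, which is impossible. So $\epsilon_Y\ne\epsilon_Z$, and we may assume that $\omega:=\epsilon_Z\ne1$. Then $Z$ is isolated. By Lemma~\ref{lem:isolated}, both $d_X$ and $d_Y$ divide $d_Z$, and
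\begin{equation}\label{eq:linear}
1+\overline{\zeta_X}\,d_X+\overline{\zeta_Y}\,d_Y+\overline{\zeta_Z}\,d_Z=0 .
\end{equation}

{\it Case 1: $d_X=d_Z$ or $d_Y=d_Z$.} We can arrange that $d_Y=d_Z$. Indeed, if $\epsilon_Y\ne1$, then $Y$ is also isolated, and $d_Z$ divides $d_Y$ by Lemma~\ref{lem:isolated}(1). If $\epsilon_Y=1$, then we are free to exchange $X$ and $Y$.

Now $d_X$ divides the last three terms of \eqref{eq:linear} in the ring of algebraic integers, so $d_X=1$. As $d_Y=d_Z$, the group of invertible objects in $B$ has order $2$ or $4$. Thus $X$ has order $2$ or $4$, and $\theta_X=\epsilon_X=1$. Every power of $X$ then has trivial twist, and (b) holds.

{\it Case 2: $d_X$ and $d_Y$ are proper divisors of $d_Z$.} Since $d_Z$ is odd, both are at most $d_Z/3$. By \eqref{eq:linear},
\[
d_Z\le1+d_X+d_Y\le1+\tfrac23\,d_Z .
\]
Hence $d_Z=3$ and $d_X=d_Y=1$. Equality in the triangle inequality forces $\zeta_X=\zeta_Y=1$ and $\zeta_Z=-1$. By Lemma~\ref{lem:group}, $\{\one,X,Y\}=\{\one,g,g^2\}$ is a group of order three that fixes $Z$. Now \eqref{eq:isolated} gives $4e_{[\omega]}=\one+g+g^2-Z$ and $e_{[\omega]}Z=-e_{[\omega]}$. The last equation reads $3Z-Z^2=Z-\one-g-g^2$, so (c) holds.
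\end{proof}

\section{Fusion categories and Hopf algebras of twice-odd dimension}\label{sec:fusion}

We now apply Proposition~\ref{prop:cases} to Drinfeld centers. Fusion categories are treated in Section~\ref{sec:fusion-main}, and Hopf algebras in Section~\ref{sec:hopf}.

\subsection{The normal complement theorem}\label{sec:fusion-main}

\begin{proposition}\label{prop:center}
Let $\cC$ be an integral fusion category of dimension $2m$, with $m$ odd. Then $\cZ(\cC)$ has an invertible object $g$ of order two with $\theta_g=1$.
\end{proposition}

\begin{proof}
The category $\cM:=\cZ(\cC)$ has dimension $4m^2$. So it suffices to exclude cases (a) and (c) of Proposition~\ref{prop:cases}. Take $L=\sum\ell_XX$ as in Proposition~\ref{prop:lagrangian}. For $\omega\ne1$, equation \eqref{eq:projector} gives
\[
N_{e_{[\omega]}}L=S^{-1}P_\omega SL=S^{-1}P_\omega L=0 .
\]
The matrix $N_{e_{[\omega]}}$ is self-adjoint, so $L$ is orthogonal to $e_{[\omega]}=N_{e_{[\omega]}}\one$. By \eqref{eq:projector} and Proposition~\ref{prop:hadamard}, $e_{[\omega]}$ lies in the span of $B$.

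In case (a), we have $\ell_X=0$ for all $X\in B\setminus\{\one\}$. Choose $\omega=\epsilon_X$ for one such $X$. The inner product of $e_{[\omega]}$ with $L$ is then the coefficient of $\one$ in $e_{[\omega]}$. This is $\sum_{\epsilon_Y=\omega}d_Y^2/D^2>0$, a contradiction.

In case (c), take $\omega=\epsilon_Z$. Then $\ell_Z=0$, and the inner product is $\frac14(1+\ell_g+\ell_{g^2})>0$. This is again a contradiction.
\end{proof}

\begin{theorem}\label{thm:fusion}
Let $\cC$ be a fusion category of dimension $2m$, where $m$ is an odd integer. Then $\cC$ is a $\ZZ/2$-extension or a $\ZZ/2$-equivariantization of a fusion category of dimension $m$.
\end{theorem}

\begin{proof}
If $\cC$ is not integral, then it has a faithful $\ZZ/2$-grading by Proposition~\ref{prop:known}(1). If $\cC$ is integral, take $g$ as in Proposition~\ref{prop:center}. It generates a Tannakian subcategory $\Rep(\ZZ/2)$ of $\cZ(\cC)$. The image of $g$ in $\cC$ is either $\one$ or a non-trivial invertible object. By Proposition~\ref{prop:known}(2), $\cC$ is a $\ZZ/2$-extension in the first case and a $\ZZ/2$-equivariantization in the second.
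\end{proof}

\begin{corollary}\label{cor:solvable}
Let $\cC$ be a fusion category of dimension $2m$, with $m>1$ odd.
\begin{enumerate}[(1),font=\upshape]
\item $\cC$ has a fusion subcategory of dimension $m$ or of dimension $2$.
\item If $m$ has at most two prime divisors, then $\cC$ is solvable in the sense of \cite{ENO2}.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take the neutral component of the extension, or the subcategory $\Rep(\ZZ/2)$ of the equivariantization. For (2), fusion categories of dimension $p^aq^b$ are solvable by \cite[Theorem~1.6]{ENO2}, and solvability is preserved under extension and equivariantization by solvable groups \cite[Proposition~4.5]{ENO2}.
\end{proof}

\subsection{Semisimple Hopf algebras}\label{sec:hopf}

\begin{corollary}\label{cor:hopf}
Let $H$ be a semisimple Hopf algebra of dimension $2m$, with $m$ odd. Then $H$ or $H^*$ has a central group-like element of order two. Consequently, $H$ or $H^*$ is a central extension of an $m$-dimensional Hopf algebra by $\CC[\ZZ/2]$.
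\end{corollary}

\begin{proof}
Identify $\cZ(\Rep(H))$ with the category of Yetter--Drinfeld modules over $H$. The object $g$ of Proposition~\ref{prop:center} is one-dimensional. So its action is given by a character $\alpha$ of $H$, and its coaction by a group-like element $x\in H$, subject to
\[
\alpha(h_{(2)})\,h_{(1)}\,x=\alpha(h_{(1)})\,x\,h_{(2)}\qquad\text{for all } h\in H .
\]
Here $x^2=1$, $\alpha^2=\varepsilon$, and $(x,\alpha)\ne(1,\varepsilon)$. The braiding $c_{g,g}$ is the scalar $\alpha(x)$, so $\alpha(x)=1$. If $\alpha=\varepsilon$, then the displayed equation says that $x$ is central in $H$. If $x=1$, then it says that $\alpha$ is central in $H^*$.

It remains to exclude the case in which $x$ and $\alpha$ both have order two. Consider the left coideal subalgebra
\[
R:=\{h\in H\mid \alpha(h_{(2)})\,h_{(1)}=h\}.
\]
As an $H^*$-module, $H$ is free of rank one. So it is free over $\CC\langle\alpha\rangle$ by the Nichols--Zoeller theorem \cite{NZ}, and $\dim R=m$. Since $\alpha(x)=1$, we have $x\in R$. Thus $R$ is a left $(H,\CC\langle x\rangle)$-Hopf module, and it is free over $\CC\langle x\rangle$, again by \cite{NZ}. This is impossible because $m$ is odd.
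\end{proof}

\section{Examples and questions}\label{sec:examples}

We finish by testing the statements above on examples [Section~\ref{sec:sharp}], and with an application and a question [Section~\ref{sec:ques}].

\subsection{On the cases and the hypotheses}\label{sec:sharp}

\begin{example}
Both alternatives in Theorem~\ref{thm:fusion} are needed. The category $\Vect_{S_3}$ is a $\ZZ/2$-extension. It is not a $\ZZ/2$-equivariantization, because $S_3$ has trivial center. For the same reason, the $\ZZ/2$-equivariantization $\Rep(S_3)$ has no non-trivial grading. The theorem fails when $4$ divides the dimension, as $\Vect_{A_5}$ satisfies neither alternative.
\end{example}

\begin{example}
Each case of Theorem~\ref{thm:modular} occurs. The semion category falls under (a), and $\cZ(\Vect_{S_3})$ falls under (b). The modular category of $\mathfrak{sl}_3$ at level $3$ is integral of dimension $36$, with simple objects of dimensions $1,1,1,3,2,2,2,2,2,2$. It has no invertible object of order two, so it falls only under (c).
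\end{example}

\begin{example}
Integrality cannot be dropped from Theorem~\ref{thm:modular}. The modular category of $G_2$ at level $10$ has dimension
\[
588\,\prod_{r}\big(4\sin^2\pi r\big)^{-1},\qquad
r\in\big\{\tfrac1{42},\tfrac1{14},\tfrac2{21},\tfrac5{42},\tfrac17,\tfrac3{14}\big\}.
\]
No denominator in this list is a power of $2$, so each factor $4\sin^2\pi r$ is a unit at the places over $2$. The dimension is therefore $4$ times a unit at these places. But the category has no non-trivial invertible object, so none of (a), (b), (c) holds.
\end{example}

\subsection{Simple fusion rings, and the non-semisimple case}\label{sec:ques}

\begin{example}
Liu--Palcoux--Ren \cite{LPR} interpolate the character rings of the groups $\mathrm{PSL}(2,q)$ to simple integral fusion rings $R_q$, defined for all integers $q\ge4$. This raises the problem of whether $R_q$ can be categorified when $q$ is not a prime power. For even $q$, the ring $R_q$ has dimension $q(q^2-1)$. So by Corollary~\ref{cor:solvable}(1), $R_q$ is not the Grothendieck ring of a complex fusion category for any $q\equiv2\pmod4$ with $q\ge6$. The case $q=6$, of dimension $210$, was excluded by another method in \cite{LPR2}.
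\end{example}

Without the assumption of semisimplicity, finite tensor categories of prime dimension and Hopf algebras of dimension $pq$ have recently been classified \cite{EGNO2,ZLY}. This suggests the question below.

\begin{question}\label{ques:nonss}
Does Corollary~\ref{cor:hopf} hold for every complex Hopf algebra of twice-odd dimension?
\end{question}

Our argument does not answer it. In particular, the divisibility in Lemma~\ref{lem:isolated}(1) rests on \eqref{eq:symmetry}, which uses that quantum dimensions and Frobenius--Perron dimensions agree.

\end{document}
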